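# Sharp Strichartz estimates for the quantum bouncing ball and the Friedlander model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove semiclassical Strichartz estimates with the optimal loss $1/6$ for the Schrödinger equation on the half-line with a linear potential, and in the Friedlander model of a convex domain in every dimension $d\ge3$. The endpoints are included and there is no $\varepsilon$-loss. For $d=2$ we obtain the optimal estimates for spatial exponents $r<14$.

## 1. Introduction

Let $n=d-1$, $\mathbb R^d_+=\{(x,y):x>0,\ y\in\mathbb R^n\}$ and $D=-i\partial$. Let $Q$ be a positive definite quadratic form on $\mathbb R^n$. For $0<h<1$ consider the Dirichlet realisations of
$$A_h=h^2D_x^2+x\quad(d=1),\qquad A_h=h^2\big(D_x^2+|D_y|^2+xQ(D_y)\big)\quad(d\ge2).$$
Fix $\psi\in C_c^\infty(\mathbb R)$, supported in $(0,\infty)$ if $d\geq2$. For $2\le q,r\le\infty$ put $\rho=\frac12-\frac1r$. We study the estimate
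$$\|e^{-itA_h/h}\psi(A_h)f\|_{L^q([-1,1];L^r(\mathbb R^d_+))}\le Ch^{-d\rho+1/q}\|f\|_{L^2}.\tag{S}$$
One says that (S) holds *with loss* $\alpha$ if it holds whenever $1/q\le(d/2-\alpha)\rho$.

**Previous results.**

- On compact manifolds with boundary, Blair, Smith and Sogge [BSS] proved the analogue of (S) for $q>2$, $r<\infty$, when $1/q\le2\rho/3$ ($d=2$) or $1/q\le\rho$ ($d\ge3$).
- For $d\ge2$, Ivanovici [I2] proved (S) with loss $1/4$. She also showed that $1/4$ is the true loss in the pointwise dispersive estimate.
- For $d=1$, Ivanovici [I3, Theorem 4] proved (S) with loss $\frac16+\frac5{114}$. She announced a similar result for $d\geq2$ without proof.
- Gallery modes force a loss of at least $1/6$ [I1].

To my knowledge these are the best previous results. Conjecture 1 of [I3] predicts loss $\frac16+\varepsilon$ in all dimensions, as a consequence of unproved Lindelöf-type bounds for exponential sums. Our result is unconditional.

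**Theorem 1.** *Let $d\ge1$ and $2\le q,r\le\infty$ satisfy*
$$\frac1q\le\Big(\frac d2-\frac16\Big)\Big(\frac12-\frac1r\Big).\tag{1}$$
*If $d=2$, assume also $q>14/5$. Then* (S) *holds.*

*Conversely,* (1) *is necessary for* (S), *provided $\psi\not\equiv0$ when $d\ge2$, and $\psi(0)\ne0$ when $d=1$.*

Thus the range of (S) is completely determined for $d\ne2$.

- For $d=1$ the endpoint $(q,r)=(76/11,\infty)$ of [I3] becomes $(6,\infty)$.
- For $d=3$ the endpoint $(2,10)$ of [I2] becomes $(2,8)$.
- For $d=2$ the theorem covers every pair in (1) with $r<14$.

We do not settle the range $12/5\le q\le14/5$ for $d=2$. Nor do we address the ball, or the pointwise dispersive part of the conjecture in [I3].

**Method.** As in [BSS], we decompose according to the normal energy and use estimates on the time scale of one reflection. With a summation argument, this already suffices for $d=1$. For $d\ge2$ we must also use tangential dispersion across many reflections. We show that although the pointwise dispersive estimate with loss $1/6$ is false, its space-time $L^{r'}\to L^r$ consequence holds for $r<14$ (Proposition 3). For few reflections, this is because the strong caustics are short-lived. For many reflections it follows from a sixth moment bound for sums over Airy zeros, proved by decoupling.

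**Quoted results.** Besides stationary phase, van der Corput's lemma for integrals and complex interpolation, we use the following.

**(KT)** [KT] Suppose $\|W(t)\|_{2\to2}\lesssim1$ and $\|W(t)W(s)^*\|_{1\to\infty}\le A|t-s|^{-\sigma}$. Then $\|Wf\|_{L^qL^r}\lesssim A^\rho\|f\|_2$ for $q,r\ge2$ with $1/q=\sigma\rho$ and $(q,r,\sigma)\ne(2,\infty,1)$.

**(BD)** [BD] Let $\Gamma$ be bounded in $C^3([-1,1])$ with $|\Gamma''|\sim1$. Partition $[-1,1]$ into intervals $J$ of length $\alpha$. If $\widehat{F_J}$ is supported in the $O(\alpha^2)$-neighbourhood of the graph of $\Gamma|_J$, then
$$\Big\|\sum_JF_J\Big\|_{L^6(\mathbb R^2)}\lesssim_\epsilon\alpha^{-\epsilon}\Big(\sum_J\|F_J\|_6^2\Big)^{1/2}.$$

**(E1)** [GK, Theorem 2.2] If $|f''|\sim\delta$ on an interval $J$, then $|\sum_{k\in J}e^{if(k)}|\lesssim(1+|J|)\delta^{1/2}+\delta^{-1/2}$.

**(E2)** [GK, Chapter 3] The pair $BA^3B(0,1)=(\frac{11}{30},\frac8{15})$ is an exponent pair. In particular, there are $j_0$ and $c>0$ with the following property. Suppose that on $J\subset[k_0,2k_0]$ the derivatives of $f$ of orders $1,\dots,j_0$ agree with those of $Zk^{2/3}$ up to relative error $c$, and that $Zk_0^{-1/3}\ge1$. Then
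$$\Big|\sum_{k\in J}e^{if(k)}\Big|\lesssim(Zk_0^{-1/3})^{11/30}k_0^{8/15}.$$

Throughout, $M$ is arbitrarily large and $\epsilon>0$ is arbitrarily small. Both may change from line to line.

## 2. Reduction to two kernel estimates

### 2.1. Scaling and decomposition

Nash's inequality gives $\|e^{-A_h}\|_{L^{r_0}\to L^r}\lesssim h^{-d(1/r_0-1/r)}$ for $r_0\le r$. Indeed, the form of $A_h$ is a Dirichlet form dominating $h^2\|\nabla f\|_2^2$; see [Da, §2.4]. Replacing $\psi(\lambda)$ by $e^\lambda\psi(\lambda)$, we see that (S) for $(q,r_0)$ implies (S) for $(q,r)$. We may therefore assume equality in (1). We may also assume that $h$ is small.

Replace $(t,x,y)$ by $(h^{1/3}t,h^{2/3}x,hy)$ and set $\kappa=h^{-2/3}$. The propagator becomes
$$U(t)=e^{-it(\kappa|D_y|^2+H)},\qquad H=D_x^2+xQ(D_y),\qquad t\in I=[-\kappa^{1/2},\kappa^{1/2}].$$
For $n=0$ we set $Q=1$ and omit $y$ and its dual variable. We must prove
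$$\|U(t)f\|_{L^q(I;L^r)}\lesssim\kappa^{(1/6-n/2)\rho}\|f\|_2,\qquad \frac1q=\Big(\frac n2+\frac13\Big)\rho,\tag{2}$$
for $f$ in the range of $\psi(|D_y|^2+H/\kappa)$.

Let $\theta$ be dual to $y$, and write $Q=Q(\theta)$. Let $-\omega_k$ be the zeros of the Airy function. By [I2, §2], there is a smooth increasing function $L$ with $L(\omega_k)=2\pi k$ and with the termwise differentiable asymptotic expansion
$$L(\omega)\sim\tfrac43\omega^{3/2}+\tfrac\pi2+\sum_{j\ge1}c_j\omega^{-3j/2}\qquad(\omega\to\infty).$$
The operator $D_x^2+xQ$ on the half-line has eigenvalues $Q^{2/3}\omega_k$ and normalised eigenfunctions
$$e_k(x,\theta)=\big(2\pi Q^{1/3}/L'(\omega_k)\big)^{1/2}\operatorname{Ai}(Q^{1/3}x-\omega_k).$$

Take a real $\chi\in C_c^\infty((\frac12,2))$ with $\sum_{E\text{ dyadic}}\chi^2(\lambda/E)=1$ for $\lambda>0$. Fix a small $\varepsilon_0>0$, and call $E$ *glancing* if $E\le\varepsilon_0\kappa$. Put
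$$\Pi_E=\chi(H/E)\varphi(D_y).$$
Here $\varphi$ is one of two fixed real smooth cutoffs. It is supported in an annulus if $E$ is glancing, and in a ball otherwise. We choose these cutoffs so that $f=\sum\Pi_E^2f$ for the functions $f$ in (2), with the sum over $1\lesssim E\lesssim\kappa$.

The kernel of $U(t)\Pi_E^2$ is
$$K_E(t,y;x,a)=(2\pi)^{-n}\int e^{i(y\cdot\theta-\kappa t|\theta|^2)}\varphi(\theta)^2G_E\,d\theta,\tag{3}$$
$$G_E=\sum_ke^{-itQ^{2/3}\omega_k}\chi^2(Q^{2/3}\omega_k/E)\,e_k(x,\theta)e_k(a,\theta).$$

The time between reflections is of order $\sqrt E$ for glancing $E$. The first estimate concerns shorter times.

**Proposition 2.** *There is $c_0>0$ such that, for $n\geq 0$ and $0<|t|\le c_0\sqrt E$,*
$$|K_E|\lesssim|\kappa t|^{-n/2}\min(E^{1/2},|t|^{-1/2}).$$

Let $\beta_0\in C_c^\infty((-2,2))$ be even and equal to $1$ on $[-1,1]$. Set $\beta(t)=\beta_0(t)-\beta_0(2t)$ and
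$$K_{E,\tau}=1_{t>0}\,\beta(t/\tau)K_E.$$
We regard a kernel $K(t,y;x,a)$ as an operator on functions on $\mathbb R\times\mathbb R^d_+$, acting by convolution in $(t,y)$ and integration in $a$. For kernels supported in $t\sim\tau$, define
$$[K]_r=\tau^{-2/r}(\kappa\tau)^{n(1/2-1/r)}\|K\|_{L^{r'}_{t,x,y}\to L^r_{t,x,y}}.$$
This is log-convex in $1/r$. Moreover $[K]_\infty=(\kappa\tau)^{n/2}\sup|K|$, and $[K_{E,\tau}]_2\lesssim1$ by unitarity.

**Proposition 3.** *Let $n\ge1$ and $2<r<14$. There are $C_0,c>0$ such that, for glancing $E$ and $C_0\sqrt E\le\tau\lesssim\kappa^{1/2}$,*
$$[K_{E,\tau}]_r\lesssim E^{-c}+(\sqrt E/\tau)^c+\min(\tau/E,E/\tau)^c.$$

### 2.2. Proof of Theorem 1 from the propositions

**The case $d=1$.** Let $c_E=\|\Pi_Ef\|_2$ and $u_E(t)=\|U(t)\Pi_E^2f\|_\infty$. Apply Proposition 2 and (KT) on $O((\kappa/E)^{1/2})$ time intervals. This gives
$$\|u_E\|_{L^4(I)}\lesssim(\kappa/E)^{1/8}c_E,\qquad\|u_E\|_{L^\infty}\lesssim E^{1/4}c_E.$$
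Expand the sixth power of $\sum u_E$. Put the two lowest energies in $L^\infty$ and the other four in $L^4$:
$$\int_I\Big(\sum_Eu_E\Big)^6\lesssim\kappa^{1/2}\sum_{E_1\le\dots\le E_6}\frac{(E_1E_2)^{1/4}}{(E_3E_4E_5E_6)^{1/8}}\prod_{i}c_{E_i}.$$
The fraction is at most $(E_1/E_6)^{1/8}$, and $\prod c_{E_i}\le\sum c_{E_i}^6$. So the right side is $O(\kappa^{1/2}\sum c_E^6)=O(\kappa^{1/2}\|f\|_2^6)$. This is (2) for $(6,\infty)$. Interpolation with $(\infty,2)$ gives the other pairs.

**The case $d\ge2$.** It suffices to prove (2) when $2\le q\le r<14$. For $d\ge3$ this includes the endpoint $q=2$, $r=2(3d-1)/(3d-7)\le8$. For $d=2$ it includes pairs tending to $(14/5,14)$. Interpolation with $(\infty,2)$ gives the rest.

By $TT^*$, we must show that $\sum_EK_E$ maps $L^{q'}(I;L^{r'})$ to $L^q(I;L^r)$ with norm $O(\kappa^{(1/3-n)\rho})$. Choose dyadic $\tau_E\sim\sqrt E$ with $\tau_E\ge C_0\sqrt E$, and with $\tau_E\ge|I|$ if $E$ is not glancing.

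Proposition 2 gives $|K_E|\lesssim\kappa^{-n/2}E^{1/6}|t|^{-n/2-1/3}$ for $|t|\le c_0\sqrt E$. By (KT), on every interval $J$ of length $\tau_E$,
$$\|U(t)\Pi_Ef\|_{L^q(J;L^r)}\lesssim(\kappa^{-n/2}E^{1/6})^\rho\|f\|_2.$$
The kernel $\beta_0(t/\tau_E)K_E$ couples each such interval to $O(1)$ others. Write $\beta_0$ as a Fourier integral, and use $q'\le q$ to sum over the intervals. The norm of this kernel is then $O((\kappa^{-n/2}E^{1/6})^{2\rho})$. Summing over $E\lesssim\kappa$ gives the required bound.

What remains is the sum of the $K_{E,\tau}$ and their adjoints, over glancing $E$ and dyadic $\tau_E<\tau\lesssim\kappa^{1/2}$. For each $\tau$, Proposition 3 gives $\sum_E[K_{E,\tau}]_r\lesssim1$. Apply Hölder's inequality on time intervals of length $\tau$, using $q\le r$, and sum over the intervals as before. The total norm is
$$\lesssim\sum_\tau\tau^{2/q}(\kappa\tau)^{-n\rho}=\kappa^{-n\rho}\sum_\tau\tau^{2\rho/3}\lesssim\kappa^{(1/3-n)\rho}.$$

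**Necessity.** We recall the example of [I1]. Take $\widehat f=\beta_0(\kappa^{3/4}|\theta-\theta_0|)e_1(x,\theta)$ with $\psi(|\theta_0|^2)\ne0$. For $d=1$ take $f=e_1$. When $|t|\le c\kappa^{1/2}$, the phase of $U(t)$ is affine in $\theta$ up to $O(c)$ on the support of $\widehat f$.

In the original variables, a fixed proportion of the mass therefore stays in a moving box of volume $O(h^{2/3+n/2})$ for $|t|\le c$. So the left side of (S) is $\gtrsim h^{-(2/3+n/2)\rho}\|f\|_2$, which forces (1). ∎

### 2.3. Negligible terms

For amplitudes $b$ supported in a fixed ball, stationary phase gives
$$\Big|\int e^{i(y\cdot\theta-\kappa t|\theta|^2)}b(\theta)\,d\theta\Big|\lesssim|\kappa t|^{-n/2}\|b\|_{C^j},\qquad j=j(n).\tag{4}$$
The same holds for small smooth perturbations of $|\theta|^2$.

Call a kernel *negligible* if it is $O(E^{-M}|\kappa t|^{-n/2})$. A negligible kernel with $[K]_2\lesssim E^C$ has $[K]_r\lesssim E^{-1}$ for every $r>2$.

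Suppose $E$ is glancing, or $n=0$, and apply (4) to each term of the sum over $k$ in (3). This proves both propositions for bounded $E$. By the decay of $\operatorname{Ai}$, it also shows that $K_E$ is negligible where $\max(x,a)>C_1E$, for a suitable $C_1$. *From now on $E$ is large, and in the glancing case all kernels are restricted to $0<x,a\le C_1E$.*

By (4), a part of $G_E$ contributes negligibly if it is $O(E^{-M})$ together with its $\theta$-derivatives. For non-glancing $E$ no derivatives are needed, since $|\kappa t|\lesssim E^{3/2}$. For glancing $E$ we have $Q\sim1$ and $x,a\lesssim E$. In each rapidly decreasing error below, a $\theta$-derivative then costs only a fixed power of the large parameter, so we do not mention these derivatives again.

## 3. The reflection formula and short times

Assume $|t|\lesssim E$. On the whole line, $\widetilde H=D_x^2+xQ$ has the propagator kernel [AH]
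$$S(v)=(4\pi iv)^{-1/2}\exp i\Big(\frac{(x-a)^2}{4v}-\frac{Qv(x+a)}2-\frac{Q^2v^3}{12}\Big).$$
The kernel of $f(\widetilde H)$ is
$$Q^{1/3}\int f(Q^{2/3}\omega)\operatorname{Ai}(Q^{1/3}x-\omega)\operatorname{Ai}(Q^{1/3}a-\omega)\,d\omega.\tag{5}$$

We use the Airy–Poisson formula [ILLP], namely $2\pi\sum_kL'(\omega_k)^{-1}\delta_{\omega_k}=\sum_{N\in\mathbb Z}e^{iNL}$. It gives $G_E=\sum_NG^N$, where $G^N$ is (5) with $f(\lambda)=e^{-it\lambda+iNL(Q^{-2/3}\lambda)}\chi^2(\lambda/E)$. By Fourier inversion,
$$G^N=\int F_N(t-v)S(v)\,dv,\qquad F_N(s)=\frac1{2\pi}\int e^{-is\lambda+iNL(Q^{-2/3}\lambda)}\chi^2(\lambda/E)\,d\lambda.\tag{6}$$

The terms with $|N|>E$ are negligible. To see this, note that in (5) we have $\omega\sim W:=Q^{-2/3}E\gtrsim E$. For $X\geq0$,
$$\int_{\omega\sim W}|\operatorname{Ai}^{(j)}(X-\omega)|^2d\omega\lesssim W^{j+1/2}.$$
So the integral (5) is $O(\sqrt E)$. Each integration by parts against $e^{iNL}$ gains a factor $(|t|+\sqrt W)/(|N|\sqrt W)\lesssim|N|^{-1/2}$.

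For $1\le|N|\le E$, the principal phase in $F_N$ is $-s\lambda+4N\lambda^{3/2}/(3Q)$. It is stationary at $\sqrt\lambda=Qs/(2N)$, and stationary phase gives
$$F_N(s)=\Big(\frac{Q\sqrt E}{|N|}\Big)^{1/2}e^{-iQ^2s^3/(12N^2)}\,b_N\Big(\frac{Qs}{2N\sqrt E},\theta\Big)+O\big((E+|s|)^{-M}\big).\tag{7}$$
Here $b_N$ is uniformly smooth and is supported in $[\frac23,\frac32]$ in its first variable. This is uniform as $Q\to0$. Indeed, the expansion parameters are $Q/(NE^{3/2})$ and $NQ/E^{3/2}$. Both are $O(QE^{-1/2})$, and we truncate the expansions at a high finite order.

The error in (7) is negligible. Inserting the main term into (6) produces the phase
$$\phi_N=-Q^2\alpha_N(v)-\frac{Qv(x+a)}2+\frac{(x-a)^2}{4v},\qquad\alpha_N(v)=\frac1{12}\Big(v^3+\frac{(t-v)^3}{N^2}\Big).\tag{8}$$

**Proof of Proposition 2.** Let $|t|\le c_0\sqrt E$ with $c_0$ small.

*The terms $2\le|N|\le E$.* On the support of the amplitude, $Q|v|\sim|N|\sqrt E$ and $|t-v|\le\frac32|v|$. Hence
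$$-\partial_v\phi_N\gtrsim Q^2v^2+Q(x+a)+(x-a)^2/v^2.$$
Both the amplitude and $\partial_v\phi_N$ obey symbol bounds on the scale $|v|$. The integral is trivially $O(\sqrt E)$, and each integration by parts gains $(Q^2|v|^3)^{-1}\lesssim E^{-3/2}$. These terms are negligible.

*The terms $N=\pm1$.* The substitution $\zeta=-Qv/2$ turns the main term of $G^N$ into $\int e^{i\phi}b(\zeta/\sqrt E,\theta)\,d\zeta$. Here $b$ is uniformly smooth, $|\zeta|\sim\sqrt E$ on its support, and
$$\phi=-t\zeta^2+(x+a)\zeta-\frac{Qt^2\zeta}2-\frac{Q^2t^3}{12}-\frac{Q(x-a)^2}{8\zeta}.$$

Suppose first that $x+a\ge C(|t|\sqrt E+E^{-1/2})$ with $C$ large. Then $\partial_\zeta\phi\gtrsim x+a+Q(x-a)^2/E$. The integral and its $\theta$-derivatives are therefore $O(\sqrt E\,((x+a)\sqrt E)^{-M})$. This is $O(\sqrt E\langle tE\rangle^{-1})$, and (4) gives the claim.

Now suppose that $x+a\le C(|t|\sqrt E+E^{-1/2})$. If $|t|\le1/E$, then $\phi$ has bounded $\theta$-derivatives and (4) again suffices. If $|t|>1/E$, put $\zeta=\sqrt E\xi$, so that
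$$\phi=-tE\xi^2+(x+a)\sqrt E\,\xi+t^2\sqrt E\,\widetilde\phi(\theta,\xi),$$
with $\widetilde\phi$ bounded in $C^\infty$. We have $t^2\sqrt E\le c_0|t|E\lesssim c_0\kappa|t|$. Stationary phase in $\theta$ thus gives the factor $|\kappa t|^{-n/2}$, and leaves a phase with second $\xi$-derivative $-2tE(1+O(c_0))$. The remaining integral is $O(\sqrt E\,|tE|^{-1/2})$, as required.

*The term $N=0$.* Here $F_0$ is independent of $\theta$, and $|F_0(s)|\lesssim E\langle Es\rangle^{-M}$. For fixed $v$, the $\theta$-integral is
$$\mathcal I(v)=\int\exp i\big(y\cdot\theta-\kappa t|\theta|^2-Qv(x+a)/2-Q^2v^3/12\big)\varphi^2\,d\theta.$$

If $|v-t|\le|t|/2$, the two quadratic terms have the same sign, and the quartic term is a small perturbation. So $|\mathcal I(v)|\lesssim|\kappa t|^{-n/2}$.

Otherwise $|t|+|v|\lesssim|t-v|$, and we claim that $|\mathcal I(v)|\lesssim|\kappa t|^{-n/2}\langle E(t-v)\rangle^C$. For glancing $E$, put the last two terms of the phase into the amplitude in (4). For non-glancing $E$, use $|\mathcal I|\lesssim1$ and $\kappa|t|\lesssim E|t-v|$.

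Finally,
$$\int E\langle E(t-v)\rangle^{-2}|v|^{-1/2}dv\lesssim\min(E^{1/2},|t|^{-1/2}).\qquad∎$$

## 4. Proposition 3 for $\tau\le C_2E$

The constant $C_2$ will be fixed in Section 5. Put
$$T=\tau/\sqrt E,\qquad m=E/\tau\gtrsim1,\qquad V=y/(\kappa t).$$

Choose a dyadic $w_*\sim\sqrt E$ so large that, for $|v|\ge w_*$ and $\lambda\le2E$, the phase of $e^{i\lambda v}S(v)$ has derivative at most $-cv^2$. Integration by parts in $v$ shows that we may insert $\beta_0(v/w_*)$ in (6), with negligible error.

Now take $C_0$ large, so that $t-v\sim\tau$. By (7) and the decay of $F_0$, only an interval of indices $N\sim T$ contributes, and all these indices satisfy $N\ge2$.

For dyadic $w\le w_*$, let $K^w$ be the kernel (3) with $G_E$ replaced by
$$1_{t>0}\,\beta(t/\tau)\sum_{N\sim T}\int F_N(t-v)\beta(v/w)S(v)\,dv.$$

**Lemma 4.** *Let $\bar w=\max(w,m^{-1/2})$. Then*
$$[K^w]_2\lesssim\bar w/\sqrt E,\qquad[K^w]_\infty\lesssim(m/\bar w)^{1/6}+m^{-1/2}.$$

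**Proof of the $L^2$ bound.** Fix $\theta$. The $N$-th integral is the kernel of $\mathcal M_N(t,\widetilde H)$, where
$$\mathcal M_N(t,\lambda')=\frac1{2\pi}\int e^{-it\lambda}e^{iNL(Q^{-2/3}\lambda)}\chi^2(\lambda/E)\,w\widehat\beta(w(\lambda'-\lambda))\,d\lambda.$$
By Plancherel in $(t,y)$ and the spectral theorem, it suffices to show $\|\mathcal M_N(\cdot,\lambda')\|_{L^1}\lesssim\bar w$. Indeed there are $O(T)$ terms, and $T/\tau=E^{-1/2}$.

The second derivative of $NL(Q^{-2/3}\lambda)$ is $O(1/m)$. Subtract from this function its tangent line at the point of $[E/2,2E]$ nearest to $\lambda'$. This only translates $|\mathcal M_N|$ in $t$. The function $f(\lambda)$ being Fourier transformed then satisfies
$$\|f\|_2\lesssim w^{1/2},\qquad\|f'\|_2\lesssim w^{1/2}\big(w+E^{-1}+(mw)^{-1}\big).$$
Hence $\|\widehat f\|_1\lesssim(\|f\|_2\|f'\|_2)^{1/2}\lesssim\bar w$.

**Proof of the $L^\infty$ bound.** Use (7) and (8). The $\theta$-dependent part of the phase is
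$$\kappa t\,(V\cdot\theta-|\theta|^2-z_1Q^2-z_2Q),\qquad z=\frac{Z(v)}{\kappa t},\qquad Z=\big(\alpha_N,\ v(x+a)/2\big).$$
For real $N\sim T$ and $|v|\le2w_*$ we have
$$|Z|\lesssim\tau E,\quad|Z'|\lesssim E,\quad|Z''|\lesssim\sqrt E,\quad|\partial_NZ|\lesssim\tau E/T.\tag{9}$$
In particular $z=O(\varepsilon_0)$. If $V$ lies outside a fixed annulus, the $\theta$-integral is negligible.

Otherwise there is a unique nondegenerate critical point near $V/2$. Let $Q_c\sim1$ be the value of $Q$ there, and let $g_N(v)=\kappa t\,\Psi(V,z)$ be the critical value. The function $\Psi$ is smooth, and $\nabla_z\Psi=-(Q_c^2,Q_c)$. The chain rule and (9) give
$$\begin{aligned}g_N''&=-Q_c^2\Big(\frac v2+\frac{t-v}{2N^2}\Big)+O(\varepsilon_0m),\\ g_N'''&=-\tfrac12Q_c^2(1-N^{-2})+O(\varepsilon_0),\\ \partial_Ng_N'&=-Q_c^2\frac{(t-v)^2}{2N^3}+O(\varepsilon_0E/T).\end{aligned}\tag{10}$$
Note that $(t-v)/N^2\sim m$ and $(t-v)^2/N^3\sim E/T$.

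Treat the two intervals $J=\pm[w/2,2w]$ separately, and put $f_N=g_N+(x-a)^2/(4v)$. After stationary phase in $\theta$, it remains to bound
$$(m/w)^{1/2}\sum_{N\sim T}|\mathcal J_N|,\qquad\mathcal J_N=\int_Je^{if_N(v)}a_N(v)\,dv,\tag{11}$$
where $\|a_N\|_\infty+\|a_N'\|_1\lesssim1$. By (10),
$$-f_N'''\sim1+(x-a)^2/w^4.$$

We prove two bounds for $\mathcal J_N$. The first is
$$|\mathcal J_N|\lesssim\min\big(w,\ (w/m)^{1/3}+m^{-1/2}\big).\tag{12}$$
If $w\ge cm$, this follows from the third derivative test. If $w<cm$ with $c$ small, then $-g_N''\sim m$. In that case either $(x-a)^2\ll mw^3$ and $|f_N''|\sim m$, or else $|f_N'''|\gtrsim m/w$. Van der Corput's lemma gives (12) in both cases.

For the second bound, let $Y_N=\max_Jf_N'$. Since $f_N'$ is concave, $J$ splits into $O(1)$ intervals of two kinds. On the first kind, $f_N'$ is monotone and $|f_N'|\ge|Y_N|/2$. On the second kind, $Y_N>0$ and $f_N'\le Y_N/2$, so concavity gives $|f_N''|\gtrsim Y_N/w$. Hence
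$$|\mathcal J_N|\lesssim\min(w,|Y_N|^{-1})+(w/|Y_N|)^{1/2}\lesssim(w/|Y_N|)^{1/2}.\tag{13}$$

By (10), $Y_N-Y_{N+1}\gtrsim E/T$. For the $O(1)$ indices with $|Y_N|\le E/T$ we use (12). They contribute $O((m/\bar w)^{1/6})$ to (11). By (13), the other indices contribute
$$\lesssim m^{1/2}\sum_{1\le j\lesssim T}(jE/T)^{-1/2}\lesssim m^{1/2}T/\sqrt E=m^{-1/2}.\qquad∎$$

We now sum over $w$. The bound $|\mathcal J_N|\lesssim w$ in (11) shows that the pieces with $w<E^{-6}$ contribute $O(E^{-1})$ to $[\cdot]_\infty$. Therefore the remainder $K_{E,\tau}-\sum_{E^{-6}\le w\le w_*}K^w$ has $[\cdot]_\infty\lesssim E^{-1}$. By Lemma 4 it also has $[\cdot]_2\lesssim1$.

For the remaining pieces, interpolation and the identity $m=\sqrt E/T$ give
$$[K^w]_r\lesssim(\bar w/\sqrt E)^{\frac2r-\frac16(1-\frac2r)}\,\big(T^{-1/6}+m^{-1/2}\big)^{1-2/r}.$$
The first exponent is positive exactly when $r<14$. The first factors then have bounded sum. Indeed they form a geometric series for $w\ge m^{-1/2}$, and the other $O(\log E)$ terms have $\bar w\lesssim1$. This proves Proposition 3 for $\tau\le C_2E$.

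## 5. Proposition 3 for $\tau\ge C_2E$

In this range we prove $[K_{E,\tau}]_r\lesssim E^{-c}$. Keep $V=y/(\kappa t)$, and put
$$R=\kappa\tau,\quad\gamma=E/\kappa,\quad\ell_0=\max(1,E^2/\tau),\quad\mathcal D=(E/\ell_0)^{1/2}=\min(E,\tau/E)^{1/2}.$$
Since $E\le\tau\lesssim\kappa^{1/2}$,
$$R\gtrsim E^3,\qquad\gamma\lesssim E^{-1},\qquad\gamma^2\lesssim R^{-1/2},\qquad1+\gamma R^{1/2}\lesssim\ell_0^{1/2}\le E^{1/2}.\tag{14}$$

### 5.1. The kernel as an exponential sum

The $k$-th term of (3) has phase $\kappa t$ times
$$V\cdot\theta-|\theta|^2-\kappa^{-1}\omega Q(\theta)^{2/3},\qquad\omega=\omega_k.$$
Each $\theta$-derivative of its amplitude costs $O(E^{3/2})=O(R^{1/2})$. So, with negligible error, we may smoothly restrict $V$ to a fixed annulus.

For $|\omega|\lesssim E$, let $\theta_c(V,\omega)$ be the critical point, and write the critical value as $|V|^2/4-\Omega(\omega)/\kappa$. Define
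$$g(\omega)=Q(\theta_c)^{1/3},\qquad p(x,\omega)=\omega-g(\omega)x.$$
Then $g\sim1$, $g^{(j)}=O(\kappa^{-j})$, $\Omega'=g^2$ and $\partial_\omega p=1+O(\gamma)$. Moreover
$$\theta_c=\frac V2-\frac\omega{2\kappa}\nabla(Q^{2/3})(V/2)+O(\gamma^2).\tag{15}$$
For a function $B(t,V,x,a)$, write
$$\mathcal K(B)=R^{-n/2}e^{i\kappa t|V|^2/4}B.$$

**Lemma 5.** *Up to a negligible kernel, $K_{E,\tau}=\mathcal K(B)$, where $B$ is a sum of $O(\log^2E)$ terms $(E\mu\mu')^{-1/2}\Sigma$ with*
$$\Sigma=\sum_kb(t,V,x,a,\omega_k)e^{i\Phi(\omega_k)},$$
$$\Phi=-t\Omega(\omega)+\tfrac23\iota\,p(x,\omega)^{3/2}+\tfrac23\iota'p(a,\omega)^{3/2}.$$
*Here $1\le\mu,\mu'\lesssim\sqrt E$ are dyadic and $\iota,\iota'\in\{0,\pm1\}$. Let $\mu_-=\min(\mu,\mu')$ and $\mu_+=\max(\mu,\mu')$. The amplitude $b$ is defined for $|x|,|a|\lesssim E$ and has the following properties.*

1. *On its support, $t\sim\tau$, $\omega\sim E$ and $|p(x,\omega)|\lesssim\mu^2$. If $\iota\neq0$, then $p(x,\omega)\sim\mu^2$ there.*
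2. *It remains bounded under any product of $\tau\partial_t$, $E^{-1}\partial_V$, $\mu^2\partial_x$, $\mu'^2\partial_a$ and $\mu_-^2\partial_\omega$.*
3. *If $\iota=0$, these bounds are $O(\mu^{-M})$.*

*The same holds with $(a,\mu',\iota')$ in place of $(x,\mu,\iota)$.*

**Proof.** The asymptotics of the Airy function give
$$\operatorname{Ai}(-p)=\sum_{\mu\ge1}\sum_\iota\mu^{-1/2}e^{\frac23i\iota p^{3/2}}A_{\mu,\iota}(p/\mu^2).$$
Here $A_{\mu,\pm1}$ is bounded in $C_c^\infty([\frac14,4])$, and $A_{\mu,0}=O(\mu^{-M})$ in $C_c^\infty([-4,4])$. Insert this for both Airy factors in (3), and recall that $L'(\omega)\sim\sqrt E$.

Smoothly restrict the integral to $|\theta-\theta_c|\le c/E$, with $c$ small. On the complement, each integration by parts gains $E^{5/2}/R\lesssim R^{-1/6}$. So the error is negligible.

Substitute $\theta=\theta_c+R^{-1/2}\zeta$. Then $\omega-Q(\theta)^{1/3}x=p+p_1$, where $p=p(x,\omega)$ and $|p_1|\lesssim\min(c,E^{-1/2}|\zeta|)$. All $\zeta$-derivatives of $p_1$ of positive order are $O(E^{-1/2})$. Since $\mu\lesssim\sqrt E$, the factor
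$$\exp\big(\tfrac23i\iota((p+p_1)^{3/2}-p^{3/2})\big)$$
has bounded $\zeta$-derivatives. The same holds at the point $a$.

After extracting $R^{-n/2}(E\mu\mu')^{-1/2}e^{i\kappa t|V|^2/4+i\Phi}$, we are left with
$$b=\int e^{i\Theta(\zeta)}\mathcal A(\zeta)\,d\zeta.$$
Here $|\nabla\Theta|\sim|\zeta|$, the higher derivatives of $\Theta$ are bounded, and $\mathcal A$ is bounded with all its derivatives. Each operator in property 2 costs at most $\langle\zeta\rangle^2$. Each integration by parts in $\zeta$ gains $\langle\zeta\rangle^{-1}$. This proves properties 2 and 3. Property 1 follows from the smallness of $p_1$. ∎

By property 1, $\Sigma$ vanishes unless $|x-a|\lesssim\mu_+^2$. It involves $O(\ell)$ consecutive indices, where
$$\ell=\mu_-^2\sqrt E.$$

Regard $\omega_k=L^{-1}(2\pi k)$ as a function of a real variable $k\sim E^{3/2}$. It equals $(3\pi k/2)^{2/3}(1+O(1/k))$, with corresponding derivative bounds. Thus $\Omega_k:=\Omega(\omega_k)$ satisfies $\partial_k\Omega_k\sim E^{-1/2}$ and $-\partial_k^2\Omega_k\sim E^{-2}$. The Airy phases satisfy
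$$|\partial_k^j\,p(x,\omega_k)^{3/2}|\lesssim\mu^3(\mu^2\sqrt E)^{-j}.\tag{16}$$
For $j=2$ this is $O(1/E)$. We fix $C_2$ so large that $\partial_k^2\Phi\sim\tau/E^2$.

By (E1) and partial summation, or trivially if $\ell_0=1$,
$$\text{every subsum of $\Sigma$ over $O(\ell_0)$ consecutive indices is }O(\ell_0^{1/2}).\tag{17}$$
Hence $|\Sigma|\lesssim\ell\ell_0^{-1/2}+\ell_0^{1/2}$, which gives
$$(E\mu\mu')^{-1/2}|\Sigma|\lesssim\mathcal D\,\frac{\mu_-}{\sqrt E}+\mu_+^{-1/2},\qquad[K_{E,\tau}]_\infty\lesssim\mathcal D\log^2E.\tag{18}$$

### 5.2. The sixth moment

We need a variable-coefficient form of (BD). Results of this kind are known; compare [BHS]. We include a proof by the iteration of Pramanik and Seeger [PS].

**Lemma 6.** *Let $W\subset\mathbb R^2$ be a fixed ball and $J_0$ a fixed interval. Let $\phi(s,\nu)$ be real, with bounded derivatives on $2W\times J_0$, and suppose $|\det\partial_s(\phi_\nu,\phi_{\nu\nu})|\gtrsim1$. Let $\nu_k\in J_0$ be at most $\Lambda^C$ points, and let $a_k$ be bounded in $C_c^\infty(W)$. Put $f_J=\sum_{\nu_k\in J}a_ke^{i\Lambda\phi(\cdot,\nu_k)}$. Then for dyadic $\alpha$ with $\Lambda^{-1/2}\lesssim\alpha\le1$,*
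$$\|f_{J_0}\|_6\lesssim\Lambda^\epsilon\Big(\sum_{J\text{ dyadic},\,|J|=\alpha}\|f_J\|_6^2\Big)^{1/2}+\Lambda^{-M}.$$

**Proof.** We show how to pass from an interval $J$ of length $\alpha_1\le\Lambda^{-3\epsilon}$ to its subintervals of length $\alpha_2\ge\max(\alpha_1^{4/3},\Lambda^{-1/2+\epsilon})$. Put $P=\Lambda^\epsilon\alpha_2^{-2}$. Then $P\le\min(\alpha_1^{-3},\Lambda^{1-\epsilon})$.

Use a partition of unity in $s$ at scale $P/\Lambda$, and fix $\nu_0\in J$. On each piece,
$$s'=\Lambda(\phi_\nu,\tfrac12\phi_{\nu\nu})(s,\nu_0)$$
is a change of variables with Jacobian of size $\Lambda^2$. With $\xi=\nu-\nu_0$,
$$\Lambda\phi(s,\nu)=\Lambda\phi(s,\nu_0)+s_1'\xi+s_2'\xi^2+\mathcal E.$$
For $j\ge1$ the remainder satisfies $|\partial_{s'}^j\mathcal E|\lesssim\alpha_1^3\Lambda^{1-j}\le P^{-j}$.

Remove the common phase $\Lambda\phi(s,\nu_0)$. Each summand is then a plane wave of frequency $(\xi,\xi^2)$ times a bump function at scale $P$. Up to an error $O(\Lambda^{-M})$ in $L^6$, its Fourier support lies within $\alpha_2^2$ of that frequency. Apply (BD) with loss $\Lambda^{\epsilon^2}$, change variables back, and sum over the pieces by Minkowski's inequality.

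Pass to intervals of length about $\Lambda^{-3\epsilon}$ by the triangle inequality. Iterate the step above $O(\log(1/\epsilon))$ times. If $\alpha<\Lambda^{-1/2+\epsilon}$, finish with the triangle inequality. The total loss is $\Lambda^{O(\epsilon)}$. ∎

**Lemma 7.** *Uniformly in $V$ and $a$,*
$$\frac1\tau\iint|B|^6\,dt\,dx\lesssim E^{-1/2+\epsilon}.$$
*The same holds with $x$ and $a$ interchanged.*

**Proof.** Fix one term $\Sigma$. Cover the range of $x$ by $O(\mu_+^2/\mu^2)$ intervals of length $c\mu^2$, and absorb a smooth partition of unity into $b$. On each interval only $O(\ell)$ consecutive indices occur. It suffices to show, for each interval, that
$$\frac1{\tau\mu^2}\iint|\Sigma|^6\,dt\,dx\lesssim E^\epsilon(\ell^3+\ell E^2).\tag{19}$$
Indeed,
$$\mu_+^2(E\mu\mu')^{-3}(\ell^3+\ell E^2)=E^{-3/2}\frac{\mu_-^3}{\mu_+}+\frac{E^{-1/2}}{\mu\mu'}\lesssim E^{-1/2}.$$

Suppose first that $\ell\le\ell_0$. The $\Omega_k$ are $cE^{-1/2}$-separated and $\tau\ge\sqrt E$. Integration by parts in $t$ therefore gives $\tau^{-1}\int|\Sigma|^2dt\lesssim\ell$. By (17), $|\Sigma|^4\lesssim\ell_0^2\le E^2$. This proves (19).

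Now suppose that $\ell>\ell_0$. We decouple $\Sigma$ in $L^6_{t,x}$, with loss $E^\epsilon$, into $O(\ell/\ell_0)$ blocks of $O(\ell_0)$ consecutive indices. By (17), the normalised $L^6$ norm of $\Sigma$ is then $O(E^\epsilon\ell^{1/2})$, which proves (19). The decoupling has two steps.

*Step 1: blocks of length $\ell_1=\max(\ell_0,E^{3/4})$.* There is nothing to do unless $\ell>\ell_1$. In that case $\mu\ge E^{1/8}$, so by property 3 we may assume $\iota=\pm1$.

Let $x_0$ be the centre of the $x$-interval. Define $\omega_*$ by $p(x_0,\omega_*)=0$, and put $g_0=g(\omega_*)$. Partition $t$ smoothly into intervals of length $c\mu$, with centres $t_0$. Set
$$t=t_0+\mu s_1,\quad x=x_0+\mu^2s_2,\quad\omega=\omega_*+\mu^2\nu,\quad\Lambda=\mu^3.$$
Then $s$ is small and $\nu\sim1$. Up to functions of $s$ alone or of $\nu$ alone, $\Phi=\Lambda\phi$, where
$$\phi=-g_0^2s_1\nu+\tfrac23\iota(\nu-g_0s_2)^{3/2}+O_{C^\infty}(\gamma).$$
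Thus
$$|\det\partial_s(\phi_\nu,\phi_{\nu\nu})|=\tfrac14g_0^3(\nu-g_0s_2)^{-3/2}+O(\gamma)\sim1.$$
Apply Lemma 6 with $\alpha\sim\ell_1/(\mu^2\sqrt E)$. This is allowed because $\alpha\gtrsim E^{1/4}\mu^{-2}\gtrsim\Lambda^{-1/2}$. The resulting blocks do not depend on $t_0$, so we can sum over $t_0$ by Minkowski's inequality.

*Step 2: blocks of length $\ell_0$.* This step is needed only if $\ell_0<E^{3/4}$. Fix $x$. After splitting each block into $O(1)$ parts, we may assume $k=k_0+j$ with $|j|\le cE^{3/4}$. Let $f_k(t)$ be the summands, and put $\eta=E^\epsilon/\tau$. Up to errors $O(E^{-M}\tau^{1/6})$ in $L^6$, we may assume that $f_k$ has spectrum within $\eta$ of $-\Omega_k$.

Put $\sigma=\partial_k\Omega_k|_{k=k_0}\sim E^{-1/2}$ and $\Gamma(j)=\Omega_{k_0+j}-\Omega_{k_0}-j\sigma$. Define
$$F(t,u)=\sum_jf_{k_0+j}(t)\,e^{it(\Omega_{k_0}+j\sigma)}e^{-iju}.$$
This function is $2\pi$-periodic in $u$, and $|F(t,\sigma t)|=|\sum f_k(t)|$. Its $t$-spectrum lies in $[-\sigma/10,\sigma/10]$, since $|\Gamma|\lesssim c^2E^{-1/2}$ and $\eta\ll\sigma$. The two-sided Plancherel–Pólya sampling inequality therefore gives
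$$\int\Big|\sum f_k\Big|^6dt=\frac1\sigma\int_0^{2\pi}\sum_{l\in\mathbb Z}\Big|F\Big(\frac{u+2\pi l}\sigma,u\Big)\Big|^6du\sim\int_0^{2\pi}\!\!\int_{\mathbb R}|F|^6\,dt\,du.$$
The same equivalence holds for every sub-block.

The spectrum of $F$ lies within $\eta$, in the $t$-frequency, of the curve $(-\Gamma(j),-j)$. Here $|\Gamma''|\sim E^{-2}$ and $|\Gamma'''|\lesssim E^{-7/2}$. After rescaling, (BD) decouples $F$ into blocks of any length at least $\max(1,E\eta^{1/2})$. To apply (BD) to a periodic function, multiply it by $\widehat{\beta_0}(\delta u)$ and let $\delta\to0$.

Since $E\eta^{1/2}\le E^\epsilon\ell_0$, we reach blocks of length $E^\epsilon\ell_0$. The triangle inequality then gives blocks of length $O(\ell_0)$. ∎

### 5.3. From the sixth moment to an operator bound

**Lemma 8.** $[K_{E,\tau}]_{12}\lesssim E^\epsilon\mathcal D^{-1/6}$.

**Proof.** We interpolate between an $L^\infty$ bound and an $L^1$ bound for $B$. To preserve the tangential dispersion, we first insert a cutoff in phase space.

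Let $\delta=E^\epsilon R^{-1/2}$. Take a smooth partition of unity $\chi_j(V)$ on the annulus, adapted to cubes of side $R^{-1/2}$ with centres $V_j$. Let $\mathcal R_j$ be a box centred at $V_j/2$, with side $C(\gamma+\delta)$ in the direction $\nabla Q(V_j)$ and with all other sides $C\delta$. By (14) and (15), it contains the $\delta$-neighbourhood of every $\theta_c(V_j,\omega_k)$ that occurs.

Let $P_j$ be a Fourier multiplier in $y$ whose symbol is smooth, adapted to $2\mathcal R_j$, and equal to $1$ on $\mathcal R_j$. For a bounded function $B'$ supported in $t\sim\tau$, $0<x,a\le C_1E$, define
$$\widetilde{\mathcal K}(B')=\sum_jP_j\,\mathcal K(\chi_jB').$$

*The $L^\infty$ bound.* In the variable $y$, the functions $\chi_j$ live on boundedly overlapping cubes of side $\sim R^{1/2}$. The convolution kernels of the $P_j$ are bounded in $L^1(\langle\delta y\rangle^Mdy)$, and $\delta^{-1}\le R^{1/2}$. Hence
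$$[\widetilde{\mathcal K}(B')]_\infty\lesssim\|B'\|_\infty.\tag{20}$$

*The $L^2$ bound.* Fix $\theta$. Since $\gamma^2\lesssim\delta$, the condition $\theta\in2\mathcal R_j$ forces
$$V_j=2\theta+z\nabla Q(\theta)+O(\delta)\quad\text{for some }|z|\lesssim\gamma.$$
The supports of the corresponding $\chi_j$ therefore lie in a set $\mathcal V_\theta$ that is independent of $t$. By (14),
$$|\mathcal V_\theta|\lesssim(\gamma+\delta)\delta^{n-1}\lesssim E^{n\epsilon}\ell_0^{1/2}R^{-n/2}.$$
The Fourier transform in $y$ of $\widetilde{\mathcal K}(B')$ at $\theta$ is $O\big(R^{n/2}\int_{\mathcal V_\theta}|B'|\,dV\big)$. Plancherel in $y$ and Schur's test in $(t,x)$ now give
$$[\widetilde{\mathcal K}(B')]_2\lesssim E^{n\epsilon}\ell_0^{1/2}\Big(\sup_{V,a}\frac1\tau\iint|B'|\,dt\,dx+\sup_{V,x}\frac1\tau\iint|B'|\,dt\,da\Big).\tag{21}$$

*Interpolation.* Apply Stein's theorem to the analytic family $\widetilde{\mathcal K}(|B|^{6z-1}B)$, $0\le\operatorname{Re}z\le1$. Use (20) on $\operatorname{Re}z=0$. Use (21) and Lemma 7 on $\operatorname{Re}z=1$. At $z=1/6$ we obtain
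$$[\widetilde{\mathcal K}(B)]_{12}\lesssim E^{C\epsilon}(\ell_0/E)^{1/12}=E^{C\epsilon}\mathcal D^{-1/6}.$$

*Removing the cutoff.* Consider a single summand, with index $k$, of $\mathcal K(\chi_jB)$. Its phase $\kappa t|V|^2/4-t\Omega_k$ has $y$-gradient $\theta_c(V,\omega_k)$ and $y$-Hessian $O(R^{-1})$. A $V$-derivative of $b$ or of the Airy phases costs $O(E^{3/2})=O(R^{1/2})$. So the summand is $R^{-n/2}e^{iy\cdot\theta_c(V_j,\omega_k)}$ times a bump function at scale $R^{1/2}$.

Applying $1-P_j$ to it therefore gives
$$O\big(E^{-M}R^{-n/2}\langle R^{-1/2}(y-\kappa tV_j)\rangle^{-M}\big).$$
Summing over $j$ and $k$ shows that $K_{E,\tau}-\widetilde{\mathcal K}(B)$ is negligible. By (21) it has $[\cdot]_2\lesssim E^C$. Hence it has $[\cdot]_{12}\lesssim E^{-1}$. ∎

Interpolating Lemma 8 with (18) gives
$$[K_{E,\tau}]_r\lesssim E^\epsilon\mathcal D^{1-14/r}\qquad(12\le r<14).$$
Fix a small absolute constant $\epsilon_1>0$. If $\tau\ge E^{1+\epsilon_1}$, then $\mathcal D\ge E^{\epsilon_1/2}$, so $[K_{E,\tau}]_r\lesssim E^{-c}$. Interpolation with $[K_{E,\tau}]_2\lesssim1$ extends this to all $2<r<14$.

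### 5.4. The remaining range $C_2E\le\tau\le E^{1+\epsilon_1}$

Here $\mathcal D\le E^{\epsilon_1/2}$. Write $K_{E,\tau}=K'+K''$, where $K'$ is the restriction to $|x-a|\le E^{1/8}$.

*The kernel $K'$.* We have $e_k(x,\theta)^2\lesssim E^{-1/2}\langle\omega_k-Q^{1/3}x\rangle^{-1/2}$. The eigenvalues in $G_E$ are $cE^{-1/2}$-separated. Hence
$$\frac1\tau\int_{t\sim\tau}|G_E|^2dt\lesssim\sum_{\omega_k\sim E}e_k(x,\theta)^2e_k(a,\theta)^2\lesssim E^{-1/2}\log E.$$
Plancherel in $y$ and Schur's test give
$$[K']_2\lesssim E^{1/8-1/4}(\log E)^{1/2}\lesssim E^{-1/9}.$$
By (18), $[K']_\infty\lesssim E^{\epsilon_1}$. Therefore $[K']_r\lesssim E^{-1/63+\epsilon_1}$ for $2<r<14$.

*The kernel $K''$.* We have $[K'']_2\lesssim1$, so it suffices to prove $[K'']_\infty\lesssim E^{-c}$. Every term of Lemma 5 that contributes has $\mu_+^2\gtrsim E^{1/8}$. If $\mu_-\le E^{1/2-\epsilon_1}$, then (18) bounds the term by $O(E^{-\epsilon_1/2}+E^{-1/32})$.

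Otherwise $\mu,\mu'\ge E^{1/2-\epsilon_1}$. By (14) and (16), $-\partial_k^j\Phi$ agrees with the $j$-th derivative of $tg(0)^2(3\pi k/2)^{2/3}$ up to relative error $O(E^{-1/2+2j\epsilon_1})$. Choose $\epsilon_1<\min(\frac1{200},\frac1{5j_0})$. Then (E2) and partial summation give
$$(E\mu\mu')^{-1/2}|\Sigma|\lesssim E^{-1+\epsilon_1}\,(E^{1/2+\epsilon_1})^{11/30}\,(E^{3/2})^{8/15}\le E^{-1/60+2\epsilon_1}.$$
There are $O(\log^2E)$ terms, so $[K'']_\infty\lesssim E^{-c}$.

This completes the proof of Proposition 3, and hence of Theorem 1. ∎
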